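# Exact exponents of shortest paths in isotropic random potentials with correlations decaying faster than 1/r

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider undirected shortest paths in a $d$-dimensional continuum medium whose correlations are isotropic and decay as $r^{-a}$. Simulations have placed the threshold for the relevance of such correlations near $a=1$. We prove that for every $d\ge2$ there is an $a_d>1$ such that, for $1<a\le a_d$, the roughness and energy fluctuation exponents are exactly $\nu=3/(3+a)$ and $\omega=(3-a)/(3+a)$, without logarithmic corrections. The relation $2\nu-\omega=1$ therefore holds in this range. We also prove $2\omega+(a-1)\nu\ge1$, which excludes the uncorrelated exponents in $d=2$ for all $1<a<3/2$. Our value of $a_d$ is not explicit.

## 1 Introduction

The path of least energy through a random medium is a basic model of a line pinned by disorder. A path spanning a distance $L$ deviates from the straight line by about $L^\nu$, and its energy fluctuates by about $L^\omega$. For uncorrelated disorder in $d=2$ one expects the Kardar–Parisi–Zhang (KPZ) values $\nu=2/3$ and $\omega=1/3$.

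One may ask how slowly the correlations must decay in order to change these exponents. Schorr and Rieger [1] simulated lattice paths with isotropic correlations $r^{-a}$, where $a=1-2\rho$. They concluded that the correlations become relevant close to $a=1$, both in $d=2$ and in $d=3$.

Fedorenko, Le Doussal and Wiese [2] predicted instead that $\nu=3/(3+a)$ whenever this exceeds the uncorrelated value, in the spirit of the Weinrib–Halperin criterion [3]. They noted the disagreement with [1] and suggested that the disorder might generate a long-range elasticity.

The published rigorous results known to us give exact exponents only for $a\le1$. Lacoin [4] obtained $\nu=3/(3+a)$ for Brownian motion in a special family of Poisson potentials with $a\le1$. Dembin, Elboim and Peled [5] solved a directed model whose disorder corresponds to $a<1$. For $a>1$ the predicted $\omega$ is below $1/2$, out of reach of the usual concentration inequalities. Basu, Sidoravicius and Sly [6] and Armstrong and Bou-Rabee [7] proved $\omega<1/2$ for isotropic media of finite range, without identifying the exponent.

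In this paper we determine both exponents on an interval of values $a>1$. The outline of the upper bound follows [7]: a tail bound, a small variance and a small mean are combined across scales. Our medium has no finite range, and we obtain the small variance differently. If the variance were large, the energy would be nearly Gaussian at some scale. This step adapts a multiscale argument of Su [8], which builds on [9, 10]. A Gaussian tail is impossible, because the path can escape into many parallel channels, a mechanism familiar from Kesten's large deviation estimates [11].

Section 2 introduces the model. Section 3 contains the results and their proofs, and Section 4 summarizes them. Three technical lemmas are proved in the Appendix.

A remark on notation: the constants $C,c$ depend only on $d$, while $C',c'$ may also depend on the law of the medium.

## 2 Model

Let $d\ge2$ and $a>1$. Let $g\ge0$ be a nonzero smooth radial function supported in the ball of radius $1/2$, and let $\zeta$ be white noise on $\mathbb R^d\times[1,\infty)$. The smooth Gaussian field

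$$\phi(x)=\int r^{-(a+d+1)/2}\,g\Big(\frac{x-y}{r}\Big)\,\zeta(dy,dr)$$

has the covariance

$$G(x)=\int_1^\infty r^{-a-1}(g*g)(x/r)\,dr .$$

This is positive, and equal to a constant times $|x|^{-a}$ for $|x|\ge1$. Given $R\ge1$, we call the part of $\zeta$ with $r<R$ the *fine noise* and the rest the *coarse noise*. The fine noise at $y$ affects $\phi$ only within distance $R/2$ of $y$.

The weights are $\eta=\psi(\phi)$. Here $\psi$ is any $C^1$ function with values between two positive constants and with a bounded, strictly positive derivative. The connected correlation function of $\eta$ also decays as $|x|^{-a}$. The optimal energy is

$$T(x,y)=\min_{\gamma:x\to y}\int_\gamma\eta\,ds,$$

where all rectifiable paths are allowed, including those with overhangs. We write $T_U$ when paths are restricted to a closed convex set $U$. If the optimal path is not unique, we make any measurable choice.

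Comparison with straight segments shows that an optimal path, restricted or not, satisfies

$$\text{length}\le C'|x-y|,\qquad \text{length inside any ball of radius } r\le C'r. \tag{1}$$

Put $T_L=T(0,Le_1)$. The roughness $D_L$ is the largest distance of the corresponding path from the segment $[0,Le_1]$. By subadditivity, $\mathbb ET_L/L$ tends to its infimum. We rescale $\psi$ so that this limit is $1$, and set

$$\Delta(x,y)=T(x,y)-|x-y|,\qquad \Delta_L=T_L-L .$$

By isotropy, $\Delta(x,y)$ has the law of $\Delta_{|x-y|}$.

A Flory argument suggests the exponents. Noise of range $W$ contributes a variance $LW^{1-a}$, and a deviation $W$ costs an energy $W^2/L$. Equating the two energy scales gives

$$\nu=\frac3{3+a},\qquad \omega=\frac{3-a}{3+a},\qquad 2\omega=1+\nu(1-a). \tag{2}$$

For $a>1$, however, the expression $LW^{1-a}$ is largest at the smallest scales. A proof must show that these scales contribute much less than the expression suggests.

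## 3 Analytical results

**Theorem 1.** *For every $d\ge2$ there is $a_d\in(1,2)$, depending only on $d$, with the following property. Let $1<a\le a_d$, and let $\nu,\omega$ be given by (2). Then for all large $L$,*

$$c'L^{2\omega}\le\operatorname{Var}T_L\le C'L^{2\omega},\qquad \mathbb E\exp\Big(\frac{|\Delta_L|}{C'L^\omega}\Big)\le2,$$

$$\mathbb P(D_L>\lambda L^\nu)\le C'e^{-c'\lambda^2}\qquad(1\le\lambda\le L^{0.1}),$$

$$\mathbb P(D_L\le\varepsilon L^\nu)\le C'\varepsilon^{(a-1)/2}\qquad(L^{-\nu}\le\varepsilon\le1).$$

**Theorem 2.** *Let $1<a<d$ and $1\le w\le L$. Then*

$$\operatorname{Var}T_L\ge c'\big(\mathbb P(D_L\le w)-e^{-c'L}\big)_+^2\,L\,w^{1-a}.$$

Theorem 1 is the main result. Theorem 2 follows the method of [12, 13]; see [4] for a related bound. In terms of exponents it says $2\omega+(a-1)\nu\ge1$, which the KPZ values violate for $a<3/2$.

We use Gaussian concentration: if $f(\zeta)$ is $\ell$-Lipschitz under $L^2$ shifts of the noise, then $\mathbb Ee^{\theta(f-\mathbb Ef)}\le e^{\theta^2\ell^2/2}$. We write $\|X\|=\inf\{q:\mathbb Ee^{|X|/q}\le2\}$.

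**Lemma 1.**

(a) *$T_U(x,y)$ is Lipschitz in the coarse noise, with constant $C'(|x-y|R^{1-a})^{1/2}$.*

(b) *$\mathbb E\Delta_s\ge0$ and $\|\Delta_s\|\le C'\min(s,s^{3/5})$.*

(c) *Let $\Omega_n$ be the event that $|\Delta(x,y)|\le n^{0.65}$ whenever $|x|,|y|\le n^{1.01}$. For large $n$, $\mathbb P(\Omega_n^c)\le\exp(-n^{0.28})$. On $\Omega_n$, every optimal path with endpoints $|x|,|y|\le n^{1.005}$ stays within $n^{0.85}$ of $[x,y]$.*

### The lower bound

We prove Theorem 2. Let $u$ equal $w^{1-d}$ on the cylinder of radius $w$ around $[0,Le_1]$, and zero elsewhere. Put $\xi=\int\phi u$ and $f=G*u\ge0$.

Since $1<a<d$, we have $f\le C'w^{1-a}$ everywhere, and hence $\operatorname{Var}\xi\le C'Lw^{1-a}$. Within distance $w$ of the segment we have $f\ge c'w^{1-a}$.

The map $t\mapsto T_L(\phi+t'f)$, with $t'=t$, is Lipschitz. Where it is differentiable, its derivative is the integral of $\psi'f$ along the optimal path $\gamma$. Gaussian integration by parts therefore gives

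$$\operatorname{Cov}(T_L,\xi)=\mathbb E\int_\gamma\psi'(\phi)f\,ds. \tag{3}$$

We claim that $\int_\gamma\psi'(\phi)\,ds\ge c'L$ with probability at least $1-e^{-c'L}$. Let $M=\lfloor L\rfloor$, and let $z_l\in\mathbb Z^d$ be nearest to the point of $\gamma$ at arc length $l\le M$. There are at most $C^M$ possible sequences $(z_l)$. By (1), each of them has at most $C'r$ terms in any ball of radius $r\ge1$.

Fix such a sequence, and let $H$ be the sum over $l$ of $\sup|\phi|$ on the ball of radius $d+1$ around $z_l$. Its mean is $C'M$. The proof of Lemma 1(a) shows that its Lipschitz constant is $C'\sqrt M$. By a union bound there is a constant $B$ such that $H\le BM$ for all these sequences, with probability at least $1-e^{-c'L}$. Then $|\phi|\le2B$ on half of the first $M$ unit arcs of $\gamma$, which proves the claim.

Hence (3) is at least $c'Lw^{1-a}\big(\mathbb P(D_L\le w)-e^{-c'L}\big)$. The Cauchy–Schwarz inequality completes the proof. ∎

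### The scheme for the upper bound

Fix $\beta\in[0.45,1/2)$ with $\beta\ge(3-a)/(3+a)$. The last condition is equivalent to

$$n\,R^{1-a}\le n^{2\beta}\quad\text{for } R=n^{(1+\beta)/2},\ n\ge1. \tag{4}$$

We will show that $\|\Delta_s\|\le C's^\beta$ if $\beta$ is close enough to $1/2$, depending only on $d$.

Fix a cutoff $N_*\ge1$. Let $q(s)=s^\beta$ for $s\le N_*$, and $q(s)=N_*^\beta(s/N_*)^{3/5}$ for $s>N_*$. By Lemma 1(b), $A=\sup_s\|\Delta_s\|/q(s)$ is finite. Put

$$Q_s=Aq(s),\qquad W_s=\sqrt{sQ_s}.$$

Then

$$\|\Delta_s\|\le Q_s,\qquad \lambda^\beta\le Q_{\lambda s}/Q_s\le\lambda^{3/5}\quad(\lambda\ge1). \tag{5}$$

Our aim is to show that a large $A$ would force $\|\Delta_s\|\le Q_s/2$ for all $s$, contradicting the definition of $A$. Below, $o(1)$ refers to $A\to\infty$, uniformly in $N_*$ and in the length, with all other parameters fixed.

Call a length $s$ *active* if $Q_s\le s^{0.61}$. An inactive length satisfies $Q_s\ge A^{1/16}\min(s,s^{3/5})$, so Lemma 1(b) gives

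$$\|\Delta_s\|=o(Q_s)\quad\text{for inactive } s. \tag{6}$$

Active lengths tend to infinity with $A$. Call $n$ *admissible* if it is large and $Q_n\le n^{0.62}$. For large $A$, any fixed multiple or fraction of an active length is admissible.

**Lemma 2.** *Let $n$ be admissible, $\lambda\ge1$ and $\lambda W_n\le n^{0.88}$.*

(a) *For a box $\mathcal B$ congruent to $[0,10n]\times[-\lambda W_n,\lambda W_n]^{d-1}$,*

$$\mathbb P\Big(\sup_{x,y\in\mathcal B}|\Delta(x,y)|>tQ_n\Big)\le C\lambda^Ce^{-ct}.$$

(b) *If $|x-y|=n$, the optimal path leaves the $\lambda W_n$-neighbourhood of $[x,y]$ with probability at most $Ce^{-c\lambda^2}$.*

Next we coarse-grain paths. Let $n$ be admissible, and let $0=p_0<\dots<p_M=N$ have gaps in $[n,3n]$. A *chain* is a sequence $k=(k_0,\dots,k_M)$ in $\mathbb Z^{d-1}$ with $k_0=0$ and $|k_l-k_{l-1}|W_n\le n$. Put $\ell(k)=\sum_l|k_l-k_{l-1}|$.

The *tube* $U_l$ is the $2\sqrt dW_n$-neighbourhood of the segment from $(p_{l-1},W_nk_{l-1})$ to $(p_l,W_nk_l)$. Let $U_l^+$ be the $n^{0.9}$-neighbourhood of $U_l$, and define

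$$Z_l(k)=\min\Big\{n^{1/5},\ Q_n^{-1}\sup_{x,y\in U_l}\big|T_{U_l^+}(x,y)-|x-y|\big|\Big\}.$$

This variable depends only on the field in $U_l^+$. For bounded $M$, on $\Omega_n$ it equals $\sup_{x,y\in U_l}|\Delta(x,y)|/Q_n$.

Consider the first points at which the optimal path from $0$ to $Ne_1$ hits the planes $x_1=p_l$, taking $Ne_1$ as the last point. On $\Omega_n$, rounding these points defines a chain $k^*$. Adding the energies of the pieces gives

$$\Delta_N/Q_n\ge c\,\ell(k^*)-CM-\sum_lZ_l(k^*). \tag{7}$$

Here we used $|j|^2\ge|j|$ for integer vectors $j$.

**Lemma 3.** *Let $M$ be bounded and $A$ large.*

(a) *For every chain and every $I\subset\{1,\dots,M\}$, $\ \mathbb E\exp\big(c_0\sum_{l\in I}Z_l(k)\big)\le C^{|I|}$, where $c_0=c_0(d)>0$.*

(b) *For $\theta>0$, $\ \mathbb E\sup_k\big[\sum_lZ_l(k)^4-\theta\ell(k)\big]\le C(d,\theta)M$.*

We have $Z_l\le1+Z_l^4$ and $\mathbb E|\Delta_N|\le CMQ_n$. Thus (7) and part (b) give

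$$\mathbb E\big[\mathbf 1_{\Omega_n}\ell(k^*)\big]\le CM. \tag{8}$$

### The tails

**Proposition 1.** *There is $C_1=C_1(d)$ such that, for large $A$ and all active $N$, $\ \mathbb E\exp(4|\Delta_N|/Q_N)\le C_1$.*

*Proof.* Use $M$ equal gaps $n=N/M$. On $\Omega_n$, the ratio $\Delta_N/Q_n$ is bounded below by (7) and above by $\sum_lZ_l(0)$. Since $\sum_ke^{-c\ell(k)}\le C^M$, Lemma 3(a) gives

$$\mathbb E\big[\mathbf 1_{\Omega_n}e^{c_0|\Delta_N|/Q_n}\big]\le C^M .$$

Choose $M=M(d)$ with $c_0M^{0.45}\ge8$. By (5),

$$\mathbb P(|\Delta_N|>tQ_N)\le Ce^{-8t}+\mathbb P(\Omega_n^c).$$

For $t\le N^{0.26}$, the last term is at most $e^{-8t}$. For $t>N^{0.26}$, Lemma 1(a) with $R=1$ bounds the left side by $2\exp(-c't^2Q_N^2/N)\le e^{-8t}$. Integrating over $t$ proves the claim. ∎

### The variance

**Proposition 2.** *For every $\delta>0$ there is $K=K(d,\delta)$ with the following property. If $K^{1-2\beta}\le2$ and $A$ is large, then $\operatorname{Var}T_N\le\delta Q_N^2$ for all active $N$.*

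*Proof.* Write $T=T_N$ and suppose that $\operatorname{Var}T>\delta Q_N^2$. Let $K=m^J$, with integers $m,J\ge3$ to be chosen, and let $R=N^{(1+\beta)/2}$. Then $R=o(W_{N/K})$. By (4) and Lemma 1(a), the coarse noise contributes only $o(Q_N^2)$ to the variance.

At level $j\le J$, put $n_j=N/m^j$. Cut space into $m^j$ slabs by the planes $x_1=in_j$, $0<i<m^j$, so that the first and last slabs are half-spaces. The *noise of a slab* $S$ is the fine noise with $y\in S$. Let $\mathbb E_S$ integrate it out.

*Step 1: the effect of one slab.* For $1\le j\le J$ we claim that

$$\sum_{S\text{ at level }j}\mathbb E(T-\mathbb E_ST)^4\le Cm^jQ_{n_j}^4. \tag{9}$$

Write $n=n_j$. Extend each slab by $n$ on both sides and intersect with $0\le x_1\le N$. Take the slabs whose indices lie in one residue class modulo $3$. Their extensions partition $[0,N]$ into intervals with lengths in $[n,3n]$, after adding at most two end intervals.

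For this partition, let $x,y$ be the hitting points of the optimal path at the two ends of the extension of $S$. Let $Z_S$ be the corresponding variable $Z_l(k^*)$.

Resample the noise of $S$, and denote the new quantities by a superscript $S$. On $\Omega_n$, the parts of the old path before $x$ and after $y$ keep their energies. Thus, if $\Omega_n$ holds in both media,

$$T^S-T\le T^S(x,y)-T(x,y)\le(Z_S+Z_S^S)Q_n, \tag{10}$$

where $Z_S^S$ is evaluated on the old tube.

By locality, $Z_S^S$ is unchanged if all slabs of the class are resampled together. The medium so obtained has the original law. Lemma 3(b) for the two media, together with (8), gives

$$\sum_S\mathbb E\big[\mathbf 1_{\Omega_n}\big(Z_S^4+(Z_S^S)^4\big)\big]\le Cm^j. \tag{11}$$

By Jensen's inequality and exchangeability, $\mathbb E(T-\mathbb E_ST)^4\le2\mathbb E(T^S-T)_+^4$. The failure of $\Omega_n$ contributes negligibly, since $T\le C'N$. This proves (9).

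*Step 2: a nearly additive scale.* Put

$$V_j=\sum_{S\text{ at level }j}\mathbb E(T-\mathbb E_ST)^2 .$$

Let $S_1,\dots,S_m$ be the children of $S$, and put $y_i=\mathbb E_{S\setminus S_i}T-\mathbb E_ST$. Then

$$\mathbb E\Big(T-\mathbb E_ST-\sum_iy_i\Big)^2\le\sum_i\mathbb E(T-\mathbb E_{S_i}T)^2-\mathbb E(T-\mathbb E_ST)^2. \tag{12}$$

To see this, use the orthogonal Efron–Stein decomposition [14] over the children. A component involving exactly $b\ge1$ children has weight $\mathbf 1_{b\ge2}$ on the left and $b-1$ on the right.

In particular $V_j$ increases with $j$, and $V_0\ge\delta Q_N^2/2$. By (9) and (5), for $j\ge1$,

$$V_j\le Cm^jQ_{n_j}^2,\qquad m^jQ_{n_j}^2\le K^{1-2\beta}Q_N^2\le2Q_N^2 .$$

Hence some $j\in[1,J-1]$ satisfies $V_{j+1}-V_j\le CQ_N^2/J$. Fix this $j$ and write $n=n_j$. Note that $Q_N^2\le2V_j/\delta\le Cm^jQ_n^2/\delta$.

Choose $S$ uniformly at level $j$, independently of the medium. Set

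$$X=(T-\mathbb E_ST)/Q_n,\qquad Y_i=y_i/Q_n,\qquad Y=\sum_iY_i .$$

The preceding estimates give

$$\mathbb EX^2\ge\frac\delta4,\qquad \mathbb EX^4\le C,\qquad \mathbb E(X-Y)^2\le\frac C{\delta J},\qquad \sum_i\mathbb EY_i^4\le Cm^{1-4\beta}. \tag{13}$$

The last bound uses (9) at level $j+1$ and the identity $y_i=\mathbb E_{S\setminus S_i}(T-\mathbb E_{S_i}T)$.

*Step 3: a Gaussian lower bound on the tail.* Condition on $S$ and on all noise except that of $S$. The $Y_i$ are then independent and centred. Let $v$ be the conditional variance of $Y$.

For large $J$, (13) gives $\mathbb Ev\ge\delta/5$ and $\mathbb Ev^2\le C$. By the Paley–Zygmund inequality, $\mathbb P(v\ge\delta/10)\ge c\delta^2$. Also $\sum_i\mathbb E|Y_i|^3\le Cm^{-0.4}$, by Cauchy–Schwarz.

Let $\zeta'$ be obtained by resampling the noise of $S$, and denote its quantities by primes. Let $\mathcal G$ be the event that:

- $S$ is neither the first nor the last slab, and $v\ge\delta/10$;
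- $\Omega_n$ holds for $\zeta'$;
- $|X'|\le B$, $\ Z'_S\le B$ and $D'_N\le BW_N$.

By (11), (13) and Lemma 2(b), we have $\mathbb P(\mathcal G)\ge c\delta^2$ for a suitable $B=B(d,\delta)\ge1$ and all large $m$.

The event $\mathcal G$ is determined by $(S,\zeta')$, and the noise of $S$ in $\zeta$ is independent of $\zeta'$. We apply the Berry–Esseen inequality conditionally to $Y$, and Chebyshev's inequality to $X-Y$. For every $t\ge0$ this gives

$$\mathbb P(\mathcal G,\ X>t)\ge c\delta^2\,\overline\Phi\big((t+1)\sqrt{10/\delta}\big)-C(d,\delta)\big(m^{-0.4}+J^{-1}\big), \tag{14}$$

where $\overline\Phi$ is the standard normal tail.

*Step 4: parallel channels.* We show that, for each fixed large integer $h$,

$$\mathbb P\big(\mathcal G,\ X>C(B+h^{0.55})\big)\le\exp(-ch^{1.2})+o(1). \tag{15}$$

Let $x,y$ be the hitting points of Step 1 for the path in $\zeta'$, and let $\sigma$ be the axis of their tube. On $\mathcal G$, the number of possible axes is bounded in terms of $d$, $K$ and $B$. We may therefore discard events that have probability $o(1)$ for each possible $\sigma$.

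Write $S=\{p\le x_1<p+n\}$. On a line parallel to $\sigma$, mark points $z_1,\dots,z_4$ with first coordinates

$$p-2n^{0.9},\quad p+2n^{0.9},\quad p+n-2n^{0.9},\quad p+n+2n^{0.9}.$$

Cut $[z_2,z_3]$ into $h$ pieces of equal length $s\le2n/h$. Put $\lambda=C\sqrt h$. By (5), $\lambda W_s\le Ch^{-\beta/2}W_n$. We can thus choose at least $ch^{\beta/2}$ such lines within distance $W_n$ of $\sigma$, at mutual distances at least $3\lambda W_s$.

For each piece, let $\tau$ be the optimal energy between its endpoints within its $\lambda W_s$-neighbourhood, and put

$$\xi=\big(\mathbb E[\tau\mid\text{fine noise}]-s\big)/Q_s .$$

By Lemma 1(a) and (4), $\xi-(\tau-s)/Q_s\to0$ in probability. By Lemma 2(b), the restriction changes the energy with probability at most $e^{-h}$, if the constant in $\lambda$ is large. Hence (5) gives

$$\mathbb P(\xi>t)\le Ce^{-t}\qquad(0\le t\le h).$$

These variables depend only on the noise of $S$. Since $R=o(W_s)$, the families on different lines are independent. On one line, the even pieces are independent, and so are the odd pieces.

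Apply the exponential Markov inequality to $\min(\xi,h)$, separately for the two parities. It follows that $\sum\xi\le Ch$ along a given line with probability at least $1-e^{-h/2}$. So, except with probability $\exp(-ch^{1+\beta/2})+o(1)$, some line satisfies

$$\Delta(z_2,z_3)\le ChQ_s\le Ch^{0.55}Q_n .$$

Travel from $x$ to $y$ through the points $z_1,\dots,z_4$ of this line. The remaining costs are bounded as follows.

- The polygon is longer than $|x-y|$ by at most $CW_n^2/n=CQ_n$.
- By (5), $\Delta(z_1,z_2)$ and $\Delta(z_3,z_4)$ are $o(Q_n)$ in probability.
- On $\mathcal G$, the optimal paths in $\zeta'$ from $x$ to $z_1$ and from $z_4$ to $y$ do not feel the noise of $S$. Hence $\Delta(x,z_1)$ and $\Delta(z_4,y)$ are at most $BQ_n$.

Also $\Delta'(x,y)\ge-BQ_n$. As in (10),

$$T-T'\le T(x,y)-T'(x,y)\le C(B+h^{0.55})Q_n .$$

Since $X=X'+(T-T')/Q_n$, this proves (15).

*Step 5: the contradiction.* Take $t=C(B+h^{0.55})$ in (14). Its first term is at least $\exp(-C(d,\delta)h^{1.1})$ for large $h$. Choose $h=h(d,\delta)$ so that this exceeds $3\exp(-ch^{1.2})$. Next choose $m$ and $J$ so that the error term in (14) is below $\exp(-ch^{1.2})$. For large $A$, the bounds (14) and (15) are incompatible. ∎

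### The mean

**Proposition 3.** *For every $\kappa>0$ there is $\delta=\delta(d,\kappa)>0$ with the following property. If $A$ is large and $\operatorname{Var}T_s\le\delta Q_s^2$ for all active $s$, then $\mathbb E\Delta_s\le3\kappa Q_s$ for all $s$.*

*Proof.* Write $e(s)=\mathbb E\Delta_s$ and $\bar e=\sup_se(s)/Q_s\le1$. Let $s$ be active and put $r=s/(1+\varepsilon)$, with $\varepsilon$ small.

Consider the optimal path from $0$ to $2re_1$. Let $z$ be its first point on the sphere of radius $r$ around $0$. Let $z'$ be its last point on the sphere of radius $r$ around $2re_1$. Then

$$T_{2r}\ge T(0,z)+T(z',2re_1).$$

Except with probability $Ce^{-c\lambda^2}$, the path stays within $\lambda W_s$ of the segment $[0,2re_1]$. Assume that it does.

Cover the relevant cap of the sphere of radius $s$ by a deterministic $\varepsilon W_s$-net with at most $C(\lambda/\varepsilon)^d$ points. Let $z^+$ be the net point closest to $(1+\varepsilon)z$. Then

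$$|z-z^+|\le\varepsilon r+C\varepsilon Q_s,\qquad T(0,z)\ge T(0,z^+)-T(z,z^+).$$

For each net point, the energy from $0$ has mean $s+e(s)$ and variance at most $\delta Q_s^2$. Lemma 2(a), at the scale $\varepsilon r$ and with width parameter $C\lambda/\varepsilon$, bounds $\Delta(z,z^+)$ uniformly.

We treat $z'$ in the same way, and handle the exceptional event by Cauchy–Schwarz. The result is

$$e(2r)\ge2e(s)-C\Big[(\lambda/\varepsilon)^d\sqrt\delta+\varepsilon^{0.45}\log(\lambda/\varepsilon)+e^{-c\lambda^2}\Big]Q_s .$$

Choose $\lambda$, then $\varepsilon$, then $\delta$, so that the subtracted term is at most $\kappa Q_s$. Since $e(2r)\le2^{3/5}\bar eQ_s$, we get $e(s)/Q_s\le(2^{3/5}\bar e+\kappa)/2$. For inactive $s$, (6) gives $e(s)/Q_s\le\kappa$. Hence $\bar e\le\kappa/(2-2^{3/5})\le3\kappa$. ∎

### Proof of Theorem 1

By Propositions 2 and 3 there is $\beta_d\in[0.45,1/2)$, depending only on $d$, such that the following holds. For $\beta\ge\beta_d$ and large $A$, every active $s$ satisfies

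$$\mathbb E(\Delta_s/Q_s)^2\le\frac1{4C_1}.$$

Proposition 1, the inequality $e^x\le1+xe^x$ and Cauchy–Schwarz then give

$$\mathbb Ee^{2|\Delta_s|/Q_s}\le1+2\sqrt{C_1\,\mathbb E(\Delta_s/Q_s)^2}\le2 .$$

Together with (6), this shows $\|\Delta_s\|\le Q_s/2$ for all $s$, which contradicts the definition of $A$. So $A$ is bounded independently of $N_*$. Letting $N_*\to\infty$, we obtain for every $a>1$

$$\|\Delta_s\|\le C's^\beta,\qquad \beta=\max\Big\{\beta_d,\ \frac{3-a}{3+a}\Big\}. \tag{16}$$

Set $a_d=3(1-\beta_d)/(1+\beta_d)$, which lies in $(1,2)$. For $1<a\le a_d$ we have $\beta=\omega$, and (16) gives the upper bounds on the energy fluctuations.

The proof of Lemma 2 uses only (5), the bound $Q_n\ge n^{0.45}$ and admissibility. It therefore applies to $Q_s=C's^\omega$, and gives the upper tail of $D_L$.

Finally we apply Theorem 2 twice, using (2). With $w=\lambda L^\nu$ and a large fixed $\lambda$, it gives $\operatorname{Var}T_L\ge c'L^{2\omega}$. With $w=\varepsilon L^\nu$ and the upper bound on the variance, it gives

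$$\big(\mathbb P(D_L\le w)-e^{-c'L}\big)_+^2\le C'\varepsilon^{a-1}.$$

This is the last assertion. ∎

## 4 Summary

In the notation of [1], we have shown that

$$\nu=\frac3{4-2\rho},\qquad \omega=\frac{1+\rho}{2-\rho}$$

on an interval of negative $\rho$ ending at zero, in every dimension $d\ge2$. This confirms the prediction of [2] on that interval, for undirected paths and at arbitrary disorder strength. The roughness exponent tends to $3/4$ as $\rho\uparrow0$, so $\rho=0$ is not the point at which correlations become irrelevant. In $d=2$ the KPZ values are excluded for all $-1/4<\rho<0$.

Two limitations remain. First, $a_d$ comes from a proof by contradiction and may be very close to $1$. For $a_d<a<3/2$ we have only Theorem 2 and (16), which do not match. Second, we use rotational invariance of the medium. The corresponding statement on the lattice would require control of the curvature of the limit shape.

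## Appendix

**Proof of Lemma 1.** (a) A shift $w$ of the coarse noise changes $\phi$ by a function $\delta\phi$. Since $g\ge0$, any path $\gamma$ satisfies

$$\int_\gamma|\delta\phi|\,ds\le\|w\|_{L^2}\Big(\int_\gamma\int_\gamma G_R\Big)^{1/2}.$$

Here $G_R(x)\le C'(R+|x|)^{-a}$ is the covariance of the coarse field. For an optimal path, (1) and $a>1$ bound the double integral by $C'|x-y|R^{1-a}$. Apply this to the optimal paths before and after the shift, using that $\psi'$ is bounded.

(b) Subadditivity gives $e(s)=\mathbb E\Delta_s\ge0$. For the upper bound we use a doubling argument, as in [15]. A path from $0$ to $2se_1$ crosses the spheres of radius $s$ around both endpoints. A unit net on these spheres and part (a) with $R=1$ give

$$e(2s)\ge2e(s)-C'\sqrt{s\log(2+s)}\qquad(s\ge1).$$

Since $e(2^js)/2^j\to0$, iteration gives $e(s)\le C'\sqrt{s\log(2+s)}$. Combine this with (a) and with $|\Delta_s|\le C's$.

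(c) The probability bound follows from (a), (b) and a union bound over lattice points. On $\Omega_n$, a point $z$ of an optimal path satisfies $|x-z|+|z-y|\le|x-y|+3n^{0.65}$. This confines it to the stated neighbourhood. ∎

**Proof of Lemma 2.** (a) We use chaining, as in [7]. Write $Q=Q_n$ and $W=W_n$, and let $\mathcal B'$ be the concentric box three times larger. Let $\mathcal N_i$, $i\ge0$, be nested grids in $\mathcal B'$ with longitudinal spacing $4^{-i}n/(10\lambda)$ and transverse spacing $4^{-i}W$.

Let $M_i$ be the maximum of $|\Delta|$ over pairs in $\mathcal N_{i+1}$ at distance at most $C2^{-i}n$. There are at most $C(\lambda4^i)^{2d}$ such pairs, and each has $\|\Delta\|\le C2^{-0.45i}Q$ by (5).

Let $M_*$ be the supremum of $|\Delta|$ over all pairs in $\mathcal B'$ at distance at most $Cn^{0.9}$. After rounding to $\mathbb Z^d$ there are at most $n^C$ such pairs, each with $\|\Delta\|\le Cn^{-0.04}Q$. Union bounds show that $\Xi=Q+M_*+\sum_iM_i$ satisfies

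$$\mathbb P(\Xi>tQ)\le C\lambda^Ce^{-ct}.$$

It remains to prove $|\Delta|\le C\Xi$ on $\mathcal B$. Choose $I$ with $2^{-I}n$ within a factor $2$ of $n^{0.9}$. Let $x,y\in\mathcal B'$ have longitudinal distance in $(15\cdot2^{-j}n,\,30\cdot2^{-j}n]$. If $j>I$, then $|\Delta(x,y)|\le M_*$.

Otherwise, for $j\le i\le I$, take the points of $[x,y]$ at longitudinal distance $2^{-i}n$ from $x$ and from $y$, and round them to $\mathcal N_i$. The slope of $[x,y]$ is at most $C2^j\lambda W/n\ll1$. So the rounded points keep their order and lie within $C2^{-i}W$ of the line.

In the resulting polygon from $x$ to $y$, a leg of level $i$ exceeds its projection on the line by at most $C(2^{-i}W)^2/(2^{-i}n)=C2^{-i}Q$. The triangle inequality for $T$ gives $\Delta(x,y)\le C\Xi$ throughout $\mathcal B'$.

For the lower bound, let $x,y\in\mathcal B$ with $j\le I$. Extend the segment at both ends by the longitudinal distance $2^{-j}n$, and round the new endpoints to $\hat x,\hat y\in\mathcal N_j$. Then

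$$T(x,y)\ge T(\hat x,\hat y)-T(\hat x,x)-T(y,\hat y)\ge|x-y|-C\Xi .$$

(b) Let $z$ be the first point of the path at distance $\lambda W$ from $[x,y]$. Then

$$c\lambda^2Q\le|x-z|+|z-y|-|x-y|=\Delta(x,y)-\Delta(x,z)-\Delta(z,y).$$

Now apply (a). ∎

**Proof of Lemma 3.** (a) Lemmas 2(a) and 1(c), together with $Z_l\le n^{1/5}$, give $\mathbb Ee^{4c_0Z_l}\le C$ for a suitable $c_0(d)$.

Split the noise at $R=n^{(1+\beta)/2}$ and put $\tilde Z_l=\mathbb E[Z_l\mid\text{fine noise}]$. The $\tilde Z_l$ with $l$ of a given parity are independent, and they obey the same exponential bound by Jensen's inequality. By Lemma 1(a) and (4), $Z_l$ is $(C'/A)$-Lipschitz in the coarse noise. Apply Hölder's inequality to the even $\tilde Z_l$, the odd $\tilde Z_l$ and the differences $Z_l-\tilde Z_l$. This gives

$$\mathbb E\exp\Big(c_0\sum_{l\in I}Z_l\Big)\le C^{|I|}\exp\big(C'|I|^2/A^2\big),$$

and the last factor is harmless for large $A$.

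(b) This is a variant of a lemma in [7]. We may assume $\theta\le1$. For $j\ge0$, let $N_j(k)=\#\{l:Z_l(k)>2^j\}$ and $\theta_j=\theta2^{-5j-5}$.

We bound $\sup_k\exp(N_j(k)-\theta_j\ell(k))$ by a sum over the set $I$ of indices counted by $N_j$, and over the values of $k_{l-1},k_l$ for $l\in I$. The quantity $\ell(k)$ is at least the sum of the distances between successive specified values, starting from $k_0=0$. Summation over each value therefore contributes at most $(C/\theta_j)^{d-1}$. By (a),

$$\mathbb E\sup_ke^{N_j(k)-\theta_j\ell(k)}\le\big(1+C\theta_j^{-2d}e^{-c_02^j}\big)^M .$$

Jensen's inequality gives $\mathbb E\sup_k[N_j-\theta_j\ell]\le CM\theta_j^{-2d}e^{-c_02^j}$. Finally,

$$\sum_lZ_l^4\le M+\sum_j2^{4j+4}N_j,\qquad \sum_j2^{4j+4}\theta_j=\theta ,$$

and summing over $j$ proves (b). ∎

## References

1. R. Schorr, H. Rieger, arXiv:cond-mat/0212526.
2. A. A. Fedorenko, P. Le Doussal, K. J. Wiese, Phys. Rev. E **74**, 061109 (2006).
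3. A. Weinrib, B. I. Halperin, Phys. Rev. B **27**, 413 (1983).
4. H. Lacoin, Ann. Inst. H. Poincaré Probab. Statist. **48**, 1010 and 1029 (2012).
5. B. Dembin, D. Elboim, R. Peled, arXiv:2504.10379.
6. R. Basu, V. Sidoravicius, A. Sly, arXiv:2312.14143 and arXiv:2604.01214.
7. S. Armstrong, A. Bou-Rabee, arXiv:2610.42124.
8. Z.-Y. Su, arXiv:2611.31241.
9. M. Aizenman, J. Wehr, Commun. Math. Phys. **130**, 489 (1990).
10. S. Chatterjee, Commun. Math. Phys. **362**, 253 (2018).
11. H. Kesten, *Aspects of first passage percolation*, Lecture Notes in Mathematics **1180** (Springer, 1986).
12. J. Wehr, M. Aizenman, J. Stat. Phys. **60**, 287 (1990).
13. C. M. Newman, M. S. T. Piza, Ann. Probab. **23**, 977 (1995).
14. B. Efron, C. Stein, Ann. Statist. **9**, 586 (1981).
15. C. D. Howard, C. M. Newman, Ann. Probab. **29**, 577 (2001).
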